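\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Comp}{\mathrm{Comp}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\tnu}{\tilde{\nu}}
\DeclareMathOperator{\Kaz}{Kaz}
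\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sys}{sys}

\title{Uniform spectral gaps and the failure of Yoccoz's conjecture for moduli spaces of abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yoccoz's extension of Selberg's Eigenvalue Conjecture to strata of abelian differentials is false in every genus $g\geq 2$, and the spectral gap of the hyperelliptic components is $O(1/g)$ even at level one. For a fixed component, we show that Magee's uniform spectral gap holds at every level, and for every unitary representation of the symplectic monodromy group without invariant vectors.
\end{abstract}

\section{Introduction}

Selberg \cite{Selberg} showed that the first non-zero Laplace eigenvalue of a congruence cover of the modular surface is at least $\frac{3}{16}$, and he conjectured that it is at least $\frac14$. Since $\SL_2(\R)/\SL_2(\Z)$ parameterizes flat tori of area one, both statements have counterparts for flat surfaces of higher genus.

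Let $S$ be a closed surface of genus $g\geq2$, and let $\M$ be a connected component of a stratum $\HH(\kappa)$ of unit area abelian differentials on $S$ with labeled zeros. For $q\geq1$, the \emph{congruence cover} $\M(q)\to\M$ is obtained by dividing only by those mapping classes that act trivially on $H_1(S,\Z/q\Z)$. It may be disconnected, and $\M(1)=\M$. The group $\SL_2(\R)$ acts on $\M(q)$ and preserves the Masur--Veech measure. Its orbits give a foliation of $\SO(2)\backslash\M(q)$ with hyperbolic leaves, and we write $\lambda_1(\M(q))$ for the bottom of the non-zero spectrum of the Laplacian along these leaves. A spectral value $\frac14(1-u^2)$ with $0<u<1$ corresponds to the complementary series representation $\Comp^u$.

Avila, Gou\"ezel and Yoccoz \cite{AGY} proved that $\lambda_1(\M)>0$. Avila and Gou\"ezel \cite{AG} proved that the spectrum in $(0,\frac14)$ consists of isolated eigenvalues of finite multiplicity, and asked whether Masur--Veech measures have any. Such eigenvalues were known to occur for some Teichm\"uller curves \cite{AG,MS}. For strata, the following conjecture is recorded in \cite[Conjecture 1.3]{Magee}.

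\begin{conjecture}[Yoccoz]\label{conj}
For every $\M$ and every $q\geq2$ one has $\lambda_1(\M(q))\geq\frac14$. Equivalently, no complementary series occurs in $L^2(\M(q))$.
\end{conjecture}

The main result in this direction is due to Magee \cite[Theorem 1.4]{Magee}.

\begin{thm}[Magee]\label{thm:magee}
For every $\M$ there are $\epsilon>0$ and an integer $Q_0$ such that $\lambda_1(\M(q))\geq\epsilon$ whenever $q$ is coprime to $Q_0$.
\end{thm}

A version for relative homology was obtained by Magee, R\"uhr and Guti\'errez-Romo \cite{MR}. Theorem \ref{thm:magee} leaves three questions: whether $Q_0$ is needed, whether $\epsilon$ can be made independent of $\M$, and whether $\epsilon=\frac14$ is allowed. We show that the answer to each is no. Our first theorem removes $Q_0$.

\begin{thm}\label{thm:all}
For every component $\M$ there are $\epsilon,\eta,\delta,C>0$ such that the following hold for \textbf{all} $q\geq1$.
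\begin{description}
\item[A.] $\lambda_1(\M(q))\geq\epsilon$.
\item[B.] No $\Comp^u$ with $u>1-\eta$ occurs in $L^2(\M(q))$.
\item[C.] If $f_1,f_2\in L^2(\M(q))$ have mean zero on each connected component, then for $t\geq 0$
\[
|\langle f_1\circ a_t,f_2\rangle|\leq Ce^{-\delta t}\,\|f_1\|_K\,\|f_2\|_K .
\]
Here $a_t$ is the Teichm\"uller flow, $\|f\|_K=\|f\|_{L^2}+\|\partial_\theta f\|_{L^2}$, and $\partial_\theta$ generates the action of $\SO(2)$.
\end{description}
\end{thm}

This is a special case of a general transfer principle. Let $\N=\Gamma\backslash X$ be any affine invariant submanifold, where $X$ is a connected lift to Teichm\"uller space and $\Gamma$ is its stabilizer in the mapping class group. A unitary representation $(\rho,V)$ of $\Gamma$, of any dimension, defines a flat bundle over $\N$. Let $\lambda(\N;\rho)$ be the bottom of the spectrum of the foliated Laplacian on its sections. For a finite non-empty $T\subset\Gamma$ put
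\[
\Kaz(\rho,T):=\inf_{\|v\|=1}\ \max_{\gamma\in T}\|\rho(\gamma)v-v\|.
\]

\begin{thm}\label{thm:transfer}
For every $\N$ and $T$ there is $c>0$ such that all unitary representations $\rho$ of $\Gamma$ satisfy
\[
\lambda(\N;\rho)\geq c\,\Kaz(\rho,T)^2 .
\]
Conversely, if $T$ generates $\Gamma$ and $\Kaz(\rho_n,T)\to0$, then $\lambda(\N;\rho_n)\to0$.
\end{thm}

For the Riemannian Laplacian this principle is due to Brooks \cite{Brooks} and Burger \cite{Burger}. As \cite[Section 1.1]{Magee} points out, their method depends on ellipticity, which the foliated Laplacian lacks. The proof of Theorem \ref{thm:magee} goes instead through transfer operators and the quasirandomness of $\Sp_{2g}(\Z/q\Z)$, and it needs every divisor $q'>1$ of $q$ to be large.

Our last theorem disproves Conjecture \ref{conj}. Components are named as in \cite{KZ}.

\begin{thm}\label{thm:false}
Conjecture \ref{conj} fails in every genus $g\geq2$. More precisely:
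\begin{description}
\item[A.] For all $g\geq2$,
\[
\lambda_1\bigl(\HH^{\hyp}(2g-2)\bigr)\leq\frac{16}{2g-1},\qquad
\lambda_1\bigl(\HH^{\hyp}(g-1,g-1)\bigr)\leq\frac{8}{g}.
\]
\item[B.] If $\M=\HH(2)$ then $\lambda_1(\M(3))\leq\frac{4}{27}$. If $\M=\HH^{\hyp}(2g-2)$ with $g\geq3$ then
\[
\lambda_1(\M(4))\leq\frac{g(2g+1)}{(g+1)(2g-1)^2}\leq\frac{21}{100}.
\]
\item[C.] If $\M$ is $\HH^{\mathrm{odd}}(4)$, $\HH(3,1)$, $\HH^{\mathrm{even}}(6)$ or $\HH^{\hyp}(g-1,g-1)$, then $\lambda_1(\M(2))$ is at most $\frac{6}{25}$, $\frac{7}{48}$, $\frac{4}{49}$ or $\frac{2g+1}{2g^2}$ respectively.
\end{description}
\end{thm}

Eigenfunctions lift to covers. So Part \textbf{A} shows that for $g\geq33$ both hyperelliptic components violate the conjecture at \emph{every} level, and it answers the question of Avila and Gou\"ezel. It also shows that the dependence of $\epsilon$ on $\M$ in Theorem \ref{thm:all} cannot be removed. Since $\frac4{27}<\frac3{16}$, even Selberg's constant fails in genus two. By \cite{AG}, whenever a bound above is less than $\frac14$, the corresponding $\lambda_1$ is a true eigenvalue. The existence of any non-zero eigenvalue was noted as unknown in \cite{Magee}.

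Our constant $\epsilon$ is not effective. We do not decide the inequality $\lambda_1(\M(q))\geq\frac14$ for the remaining components, such as the principal strata, and we do not know whether $1/g$ is the true order of magnitude in Part \textbf{A}.

\subsection{The ideas of the proof}

For Theorem \ref{thm:transfer} we must show that a section which is almost invariant under $\SL_2(\R)$ is almost parallel, including in directions transverse to the orbits. Take a sequence of such sections. Its weak limit is invariant, and hence parallel by the Hopf argument. What is lost in the limit is recorded by a \emph{microlocal defect measure}, in the sense of G\'erard \cite{Gerard} and Tartar \cite{Tartar}. This is an $\SL_2(\R)$-invariant measure on the cosphere bundle. By Forni's theorem \cite{Forni} it is carried by the stable, unstable and neutral directions of the flow. A rotation moves this set off itself, so the measure is zero. The idea that the action on covectors controls high frequencies also underlies the work of DeWitt and Dolgopyat \cite{DD} on random diffeomorphisms. To make our argument quantitative we use the Gaussian kernel, as in the Delorme--Guichardet theorem \cite{BHV}.

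For Theorem \ref{thm:false} the model is the inequality of Hersch \cite{Hersch}, Yang and Yau \cite{YY}, and Bourguignon, Li and Yau \cite{BLY}: a holomorphic map of low degree to projective space forces a small eigenvalue. Abramovich \cite{Abramovich} used it to pass from spectral gaps to lower bounds for the gonality of modular curves. We prove a foliated version and use it in the opposite direction. It says that $m$ independent `modular forms of weight $k$' on $\M(q)$ force $\lambda_1(\M(q))\leq km/(m-1)$.

Forms of small weight come from equations of curves. If $\omega$ is a fixed multiple of $dx/y$ on $y^2=\prod_{i=1}^n(x-z_i)$, then the differences $z_i-z_j$ have weight $2/(n-2)$, which tends to zero with the genus. In genus two we use the classical parameterization of $3$-torsion by the reflection group $G_{32}$, which gives four forms of weight $\frac19$.

Theorems \ref{thm:all} and \ref{thm:transfer} are proved in Sections \ref{sec:transfer} and \ref{sec:defect}, and Theorem \ref{thm:false} in Sections \ref{sec:forms} and \ref{sec:construct}.

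\section{Background}\label{sec:back}

\subsection{Affine invariant submanifolds and flat bundles}

Let $G=\SL_2(\R)$, $K=\SO(2)=\{r_\theta\}$ and $a_t=\mathrm{diag}(e^t,e^{-t})$. Let $\Sigma\subset S$ be the set of zeros. The Teichm\"uller space of a stratum has holomorphic period coordinates in $H^1(S,\Sigma;\C)=\R^2\otimes H^1(S,\Sigma;\R)$, and $\GL_2^+(\R)$ acts through the first factor.

An affine invariant submanifold \cite{EM}, with any self-crossings separated, is described by the following data. There is a connected $\GL_2^+(\R)$-invariant manifold $\hat X$, immersed in Teichm\"uller space, which period coordinates identify locally with $L\oplus iL$ for a subspace $L\subset H^1(S,\Sigma;\R)$. Its unit area locus is $X$. Its stabilizer $\Gamma$ acts properly discontinuously and commutes with $G$. Finally, $X$ carries a smooth positive $G\times\Gamma$-invariant measure $\tnu$, which induces an ergodic probability measure $\nu$ on $\N=\Gamma\backslash X$.

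Let $\Gamma(q)$ be the kernel of the action of $\Gamma$ on $H_1(S,\Z/q\Z)$. A component $\M$ of a stratum is the case $L=H^1(S,\Sigma;\R)$, and then every connected component of $\M(q)$ is isomorphic to $\Gamma(q)\backslash X$.

For a unitary representation $(\rho,V)$ of $\Gamma$, let $L^2(\N;\rho)$ be the space of strongly measurable $f:X\to V$ such that
\[
f(\gamma x)=\rho(\gamma)f(x)\quad(\gamma\in\Gamma),\qquad \|f\|_{L^2}^2:=\int_\N\|f(x)\|^2\,d\nu<\infty .
\]
It is a unitary representation of $G$. If $\Gamma'\leq\Gamma$ has finite index, then $L^2(\Gamma'\backslash X)\cong L^2(\N;\ell^2(\Gamma/\Gamma'))$.

\subsection{The foliated Laplacian}

In any unitary representation $\pi$ of $G$, the Casimir element acts on $K$-invariant vectors as a non-negative self-adjoint operator $\Delta$. We normalize it to correspond to curvature $-1$. In $L^2(\N;\rho)$ it is the foliated Laplacian. If $f$ is $K$-invariant with spectral measure $m_f$, then
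\begin{equation}\label{eq:spec}
\langle\pi(\alpha)f,f\rangle=\int_{[0,\infty)}\varphi_\lambda(t)\,dm_f(\lambda),\qquad \alpha\in Ka_tK,
\end{equation}
where $\varphi_\lambda(t)$ is the spherical function of eigenvalue $\lambda$ at hyperbolic distance $2t$. We use the standard properties
\begin{equation}\label{eq:sph}
0\leq1-\varphi_\lambda(t)\leq\lambda t^2,\qquad
\lim_{t\to0}\frac{1-\varphi_\lambda(t)}{t^2}=\lambda,\qquad
\inf_{\lambda\geq\epsilon}\bigl(1-\varphi_\lambda(1)\bigr)>0\quad(\epsilon>0).
\end{equation}

\begin{thm}[Avila--Gou\"ezel {\cite[Theorem 2.3, Remark 2.4]{AG}}]\label{thm:AG}
If $\Gamma'\leq\Gamma$ has finite index and $\delta>0$, the spectrum of $\Delta$ on $\Gamma'\backslash X$ meets $(0,\frac14-\delta)$ in finitely many eigenvalues of finite multiplicity. In particular $\lambda_1(\N)>0$.
\end{thm}

\subsection{Hyperbolicity of the Teichm\"uller flow}

For $x\in X$ with differential $\omega$, the norm of \cite{AGY} on $H^1(S,\Sigma;\C)$ is
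\[
\|w\|_x=\sup_{c}\frac{|w(c)|}{|\int_c\omega|},
\]
where $c$ runs over the saddle connections of $x$. It defines a continuous $\Gamma$-invariant Finsler metric on $X$, and clearly $\|w\|_{a_tx}\leq e^{|t|}\|w\|_x$.

Write $\cap$ for the intersection pairing, pulled back from absolute cohomology. Let $L_0(x)\subset L$ be the annihilator of $\Re\omega$ and $\Im\omega$. It is constant along $G$-orbits, and
\begin{equation}\label{eq:split}
T_xX=\mathfrak{sl}_2(\R)\oplus\bigl(\R^2\otimes L_0(x)\bigr).
\end{equation}
The derivative of $\alpha\in G$ acts on this splitting as $\mathrm{Ad}(\alpha)\oplus(\alpha\otimes1)$.

\begin{thm}[Forni \cite{Forni}]\label{thm:forni}
There is $\vartheta<1$ such that for almost every $x$ there is $C_x$ with
\[
C_x^{-1}e^{-\vartheta t}\|w\|_x\leq\|w\|_{a_tx}\leq C_xe^{\vartheta t}\|w\|_x,\qquad w\in L_0(x),\ t\geq0 .
\]
\end{thm}

This is the Oseledets theorem combined with Forni's result that the second Kontsevich--Zorich exponent of an ergodic measure is less than $1$. Relative cohomology adds only zero exponents.

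\section{Spectral gaps for flat bundles}\label{sec:transfer}

\subsection{The main technical result}

Let $\Omega=\bigcup_{0\leq t\leq1}Ka_tK$, a compact generating set of $G$. The next proposition replaces elliptic regularity. Its proof is deferred to Section \ref{sec:defect}.

\begin{prop}\label{prop:key}
Let $D\subset X$ be non-empty, open and relatively compact, and let $\epsilon>0$. There is $\delta>0$ with the following property. Let $\rho$ be any unitary representation of $\Gamma$, and let $f\in L^2(\N;\rho)$ satisfy
\[
\|f(x)\|=1\ \text{ a.e.},\qquad \sup_{\alpha\in\Omega}\|f\circ\alpha-f\|_{L^2}\leq\delta .
\]
Then the mean $f_D$ of $f$ over $D$ satisfies $\int_D\|f-f_D\|^2\,d\tnu\leq\epsilon\,\tnu(D)$.
\end{prop}

\subsection{Passage to Theorem \ref{thm:transfer}}

\begin{proof}[Proof of Theorem \ref{thm:transfer} from Proposition \ref{prop:key}]
Fix a non-empty relatively compact open set $D_0\subset X$ and put $D=D_0\cup TD_0$. Choose $\epsilon>0$ with
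\begin{equation}\label{eq:eps}
4\epsilon(|T|+1)\,\tnu(D)<\tfrac12\tnu(D_0),
\end{equation}
and let $\delta$ be given by Proposition \ref{prop:key}.

Let $\ell>\lambda(\N;\rho)$. There is a $K$-invariant unit vector $f\in L^2(\N;\rho)$ whose spectral measure is supported in $[0,\ell]$. By \eqref{eq:spec} and \eqref{eq:sph},
\begin{equation}\label{eq:almost}
\|f\circ\alpha-f\|_{L^2}^2\leq2\ell,\qquad\alpha\in\Omega .
\end{equation}
The scalar function $u(x)=\|f(x)\|$ is also a $K$-invariant unit vector satisfying \eqref{eq:almost}. By Theorem \ref{thm:AG} and \eqref{eq:sph}, its variance is $O_\N(\ell)$. Hence there is $\ell_0>0$, independent of $\rho$, such that if $\ell\leq\ell_0$ then
\begin{equation}\label{eq:half}
\|f(x)\|\geq\tfrac12\quad\text{on more than half of }D_0 .
\end{equation}
If $\ell>\ell_0$ then $\Kaz(\rho,T)^2\leq4<4\ell/\ell_0$. So assume that $\ell\leq\ell_0$.

The kernel $e^{-\|v-w\|^2}$ on $V$ is positive definite and $\Gamma$-invariant. It therefore equals $\langle E(v),E(w)\rangle$ for an equivariant map $E$ from $V$ to the unit sphere of another unitary representation of $\Gamma$ \cite[Appendix C]{BHV}. We have
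\begin{equation}\label{eq:gauss}
\|E(v)-E(w)\|^2=2-2e^{-\|v-w\|^2}\leq2\|v-w\|^2 .
\end{equation}
Put $R=\delta^2/(4\ell)$ and $F(x)=E(\sqrt R\,f(x))$. By \eqref{eq:almost} and \eqref{eq:gauss}, Proposition \ref{prop:key} applies to $F$. Thus $\|F-F_D\|\leq\frac12$ on $D$ outside a set of measure at most $4\epsilon\tnu(D)$.

By \eqref{eq:eps}, on more than half of $D_0$ we have $\|F(\gamma x)-F(x)\|\leq1$ for all $\gamma\in T$. At such a point, \eqref{eq:gauss} gives
\[
R\,\|\rho(\gamma)f(x)-f(x)\|^2\leq\log2<1,\qquad\gamma\in T.
\]
Choosing the point so that \eqref{eq:half} also holds, we get $\Kaz(\rho,T)^2\leq16\ell/\delta^2$. Letting $\ell$ decrease to $\lambda(\N;\rho)$ proves the first assertion, with $c=\min(\delta^2/16,\ell_0/4)$.

For the converse, choose unit vectors $v_n$ with $\|\rho_n(\gamma)v_n-v_n\|\to0$ for all $\gamma\in\Gamma$. Choose a continuous $\chi\geq0$ on $X$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$. After averaging, $\chi$ is $K$-invariant. The sections
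\[
f_n(x)=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}x)\rho_n(\gamma)v_n
\]
are $K$-invariant and bounded by $1$, and $\|f_n(x)-v_n\|\to0$ for each $x$. By dominated convergence, $\|f_n\|_{L^2}\to1$ and $\|f_n\circ a_1-f_n\|_{L^2}\to0$. Now \eqref{eq:spec} and \eqref{eq:sph} give $\lambda(\N;\rho_n)\to0$.
\end{proof}

\subsection{Congruence covers}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $\Lambda$ be the image of $\Gamma$ in $\Sp_{2g}(\Z)$. It has finite index, by the results of Avila, Matheus and Yoccoz \cite{AMY} and Guti\'errez-Romo \cite{GR}. As $g\geq2$, it has property (T) \cite{BHV}. Let $T\subset\Gamma$ be a finite set mapping onto a Kazhdan set of $\Lambda$. Theorem \ref{thm:transfer} gives $\epsilon\in(0,\frac14)$ such that
\[
\lambda(\M;\rho)\geq\epsilon\quad\text{for every unitary representation $\rho$ of $\Lambda$ without invariant vectors.}
\]
Decrease $\epsilon$ so that also $\epsilon\leq\lambda_1(\M)$. We have
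\[
L^2(\Gamma(q)\backslash X)\cong L^2(\M)\oplus L^2\bigl(\M;\ell^2_0(\Gamma/\Gamma(q))\bigr),
\]
where $\ell_0^2$ denotes functions of sum zero. The representation $\ell^2_0(\Gamma/\Gamma(q))$ factors through $\Lambda$ and has no invariant vectors. This proves Part \textbf{A}, and Part \textbf{B} follows with $1-\eta=\sqrt{1-4\epsilon}$.

Ratner \cite{Ratner} proved that the estimate of Part \textbf{C} holds in any unitary representation of $G$ in which $\Delta\geq\epsilon$, with $C$ and $\delta$ depending only on $\epsilon$. We apply this to the functions with mean zero on each component of $\M(q)$.
\end{proof}

The same argument applies to orbit closures, where property (T) may fail.

\begin{cor}
For every affine invariant submanifold $\N=\Gamma\backslash X$ there is $\epsilon>0$ such that $\lambda_1(\Gamma(q)\backslash X)\geq\epsilon$ for all square-free $q$.
\end{cor}

\begin{proof}
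By Filip \cite{Filip}, $\Gamma\backslash\hat X$ is quasi-projective. So the image of $\Gamma$ in $\Sp_{2g}(\Z)$ is finitely generated, and its Zariski closure has semisimple identity component \cite[4.2.9]{Deligne}. By Salehi Golsefidy and Varj\'u \cite[Theorem 1]{SGV}, the reductions of such a group modulo square-free integers form an expander family. Thus $\Kaz(\ell_0^2(\Gamma/\Gamma(q)),T)$ is bounded below for a suitable $T$. Apply Theorems \ref{thm:transfer} and \ref{thm:AG}.
\end{proof}

\section{The defect measure argument}\label{sec:defect}

In this section we prove Proposition \ref{prop:key}. We first draw two consequences of Theorem \ref{thm:forni}.

\subsection{Invariant sections}

\begin{lem}\label{lem:hopf}
A $G$-invariant $f\in L^2(\N;\rho)$ is almost everywhere constant on $X$.
\end{lem}

\begin{proof}
Extend $f$ to $\hat X$ so that it is invariant under positive scalars. Use coordinates $(u,v)=(\Re\omega,\Im\omega)\in L\times L$, in which the area is $u\cap v$. Applying the matrix $\mathrm{diag}(1,\mathrm{area}^{-1})$ defines a submersion
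\[
p:\hat X\to X,\qquad p(u,v)=\bigl(u,\,v/(u\cap v)\bigr),
\]
and $f=f\circ p$ almost everywhere.

Let $U\times U'$ be a relatively compact chart of $\hat X$, with $U$ and $U'$ balls. Choose $(u,v,v')\in U\times U'\times U'$ uniformly at random, and consider the path
\[
x_s=p\bigl(u,(1-s)v+sv'\bigr),\qquad 0\leq s\leq1.
\]
Its velocity is $iw_s$ with $u\cap w_s=0$, that is, with $w_s\in\R u\oplus L_0(x_s)$. The path $a_tx_s$ has speed $e^{-t}\|w_s\|_{a_tx_s}$, which is at most $\|w_s\|_{x_s}$. Since $\|u\|_{a_tx_s}\leq e^{-t}$, this speed tends to zero whenever $x_s$ satisfies Theorem \ref{thm:forni}. Each $x_s$ has an absolutely continuous law. By Fubini's theorem and dominated convergence, the distance between $a_tx_0$ and $a_tx_1$ tends to zero almost surely.

Let $\phi\in L^2(\N;\rho)$ be continuous, with compact support modulo $\Gamma$. Such sections are dense, and they are bounded and uniformly continuous because $\rho$ is unitary. The laws of $x_0$ and $x_1$ project to measures on $\N$ bounded by $C\nu$, for a constant $C$ depending on the chart. By the invariance of $f$ and $\nu$,
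\[
\mathbf E\|f(x_0)-f(x_1)\|=\mathbf E\|f(a_tx_0)-f(a_tx_1)\|
\leq2C\|f-\phi\|_{L^2}+\mathbf E\|\phi(a_tx_0)-\phi(a_tx_1)\| .
\]
Let $t\to\infty$ and then $\phi\to f$. We find that $f(u,v)=f(u,v')$ almost surely.

The rotation $(u,v)\mapsto(-v,u)$ preserves $f$ and takes product charts to product charts, so the same holds in the other variable. Hence $f$ is almost everywhere constant on each chart. The lemma follows because $\hat X$ is connected.
\end{proof}

Taking $\rho=\ell^2(\Gamma/\Gamma')$ shows that $G$ is ergodic on every finite cover $\Gamma'\backslash X$.

\subsection{Invariant measures on the cosphere bundle}

Let $S^*X$ be the bundle of rays in $T^*X$.

\begin{lem}\label{lem:nomeasure}
No $G\times\Gamma$-invariant measure on $S^*X$ projects to $\tnu$.
\end{lem}

\begin{proof}
Dualize \eqref{eq:split}, and identify the $G$-modules $\mathfrak{sl}_2(\R)$ and $\R^2$ with their duals. Let $\mathfrak n^+,\mathfrak a,\mathfrak n^-$ be the eigenlines of $\mathrm{Ad}(a_t)$, and let $e_\pm\in\R^2$ be non-zero with $a_te_\pm=e^{\pm t}e_\pm$. Then $T^*X$ is the direct sum of the $a_t$-invariant and $\Gamma$-invariant subbundles
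\[
E^0=\mathfrak a,\qquad E^\pm=\mathfrak n^\pm\oplus(e_\pm\otimes L_0^*).
\]
Give them the norms built from a fixed norm on $\mathfrak{sl}_2(\R)$ and the dual of $\|\cdot\|_x$. The flow is isometric on $E^0$. By Theorem \ref{thm:forni}, over almost every point it expands $E^+$ and contracts $E^-$ exponentially.

A measure as in the statement induces a finite $G$-invariant measure on $\Gamma\backslash S^*X$. Consider a ray with non-zero components in two of the three subbundles. The ratio of the norms of these components tends to $0$ or $\infty$ along the flow, provided the base point lies outside a null set. By Poincar\'e recurrence, such rays have measure zero. So the measure is carried by the rays in $Z=E^+\cup E^0\cup E^-$.

By invariance it is also carried by the rays in $r_{\pi/4}Z$. But $\mathrm{Ad}(r_{\pi/4})$ sends none of the lines $\mathfrak n^+,\mathfrak a,\mathfrak n^-$ to one of these lines, and $r_{\pi/4}$ sends neither of the lines $\R e_\pm$ to one of these two. Hence $Z\cap r_{\pi/4}Z$ is the zero section, a contradiction.
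\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Suppose the proposition fails for $D$ and $\epsilon$. Then there are representations $(\rho_n,V_n)$ and sections $f_n$ of pointwise norm one such that
\begin{equation}\label{eq:fn}
\|f_n\circ\alpha-f_n\|_{L^2}\to0\quad\text{for every }\alpha\in G,
\end{equation}
and such that the means $v_n=(f_n)_D$ satisfy
\[
1-\|v_n\|^2=\frac1{\tnu(D)}\int_D\|f_n-v_n\|^2\,d\tnu>\epsilon .
\]

\emph{Step 1: the weak limit.} Fix a non-principal ultrafilter. All limits in $n$ are now taken along it. Let $(\rho,V)$ be the ultraproduct of the $(\rho_n,V_n)$. The map
\[
L^1(X,\tnu)\to V,\qquad\phi\mapsto\Bigl(\int\phi f_n\,d\tnu\Bigr)_n
\]
has norm at most one. Hilbert spaces have the Radon--Nikodym property \cite[Chapter III]{DU}, so this map is integration against an essentially unique strongly measurable $f:X\to V$ bounded by one. By uniqueness, $f$ is $\Gamma$-equivariant, and by \eqref{eq:fn} it is $G$-invariant.

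Lemma \ref{lem:hopf} shows that $f$ is a constant $v$, which must be fixed by $\Gamma$. Averaging over $D$ shows that $v=(v_n)_n$. Put $b=1-\|v\|^2\geq\epsilon$ and $u_n=f_n-v_n$. Then $\|u_n(x)\|\leq2$, and for all $\phi\in L^1(X,\tnu)$,
\begin{equation}\label{eq:weak}
\lim\Bigl\|\int\phi\,u_n\,d\tnu\Bigr\|=0,\qquad\lim\int\phi\,\|u_n\|^2\,d\tnu=b\int\phi\,d\tnu .
\end{equation}
The second identity comes from $\|u_n\|^2=1-\|v_n\|^2-2\Re\langle u_n,v_n\rangle$. Moreover, for $\alpha\in G$ and $\gamma\in\Gamma$,
\begin{equation}\label{eq:inv}
u_n\circ\alpha-u_n\to0,\qquad u_n\circ\gamma-\rho_n(\gamma)u_n=\rho_n(\gamma)v_n-v_n\to0
\end{equation}
in $L^2$ norm on compact subsets of $X$.

\emph{Step 2: the defect measure.} Let $\Psi$ be the $*$-algebra of scalar classical pseudodifferential operators of order zero on $X$ with compactly supported Schwartz kernel. We use the following standard facts \cite[Section 18.1]{Hormander}. Elements of $\Psi$ are bounded on $L^2(X,\tnu)$. The principal symbol is a surjective $*$-homomorphism $\Psi\to C_c^\infty(S^*X)$ whose kernel consists of compact operators. It is equivariant under diffeomorphisms of $X$.

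Let $Q\subset X$ be compact. A bounded operator $A$ on $L^2(Q)$ acts on $L^2(Q)\otimes V_n$ as $A\otimes1$, with the same norm. Define
\[
\mu(A)=\lim\,\langle(A\otimes1)u_n,u_n\rangle .
\]
This does not change when $Q$ is enlarged, so it is defined for all $A\in\Psi$. We have $|\mu(A)|\leq4\tnu(Q)\|A\|$ and $\mu(A^*A)\geq0$. By the first part of \eqref{eq:weak}, $\mu$ vanishes on operators of rank one, and therefore on all compact operators on $L^2(Q)$.

So $\mu$ descends to a linear functional on $C_c^\infty(S^*X)$ which is non-negative on squares of real functions. Given $a\geq0$ in this space, take a real cutoff $\chi$ equal to $1$ on its support. For $\tau>0$ the function $a+\tau\chi^2=(\chi\sqrt{a+\tau})^2$ is such a square, and letting $\tau\to0$ gives $\mu(a)\geq0$. Thus $\mu$ is a positive Radon measure on $S^*X$.

By \eqref{eq:inv}, and because $\rho_n(\gamma)$ is unitary and commutes with $A\otimes1$, the value $\mu(A)$ is unchanged when $A$ is conjugated by an element of $G$ or $\Gamma$. So the measure $\mu$ is $G\times\Gamma$-invariant. Taking $A$ to be a multiplication operator, the second part of \eqref{eq:weak} shows that $\mu$ projects to $b\,\tnu$. Since $b>0$, this contradicts Lemma \ref{lem:nomeasure}. \qed

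\section{Modular forms and small eigenvalues}\label{sec:forms}

Let $Y=\Gamma'\backslash X$ be a connected finite cover of $\M$, with invariant probability measure $\nu_Y$. Let $\U$ be the universal cover of the orbifold $\hat Y=\Gamma'\backslash\hat X$. The action $\omega\mapsto e^s\omega$ of the additive group $\C$ lifts to $\U$.

\begin{defn}\label{def:form}
A \emph{modular form of weight $k>0$ and rank $m$} on $Y$ is a holomorphic map $F:\U\to\C^m$ with linearly independent coordinates such that
\begin{enumerate}
\item $F(e^s\omega)=e^{-ks}F(\omega)$ for all $s\in\C$;
\item each element of $\pi_1^{\mathrm{orb}}(\hat Y)$ multiplies $F$ by a constant of modulus one;
\item $\log^+\|F\|$ is integrable on $Y$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:hersch}
If $Y$ carries a modular form of weight $k$ and rank $m\geq2$, then
\[
\lambda_1(Y)\leq\frac{km}{m-1}.
\]
\end{prop}

The zero set of a non-trivial linear combination of the coordinates of $F$ is a proper analytic subset invariant under scaling, so it meets the unit area locus in a null set. In particular $F\neq0$ almost everywhere. Let $P_F(x)$ be the orthogonal projection of $\C^m$ onto the line spanned by $F(x)$. By Conditions 1 and 2, $P_F$ is a $K$-invariant function on $Y$. Its entries will be our test functions. We first center them as in \cite{Hersch,BLY}.

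\begin{lem}\label{lem:balance}
There is $A\in\SL_m(\C)$ with $\int_YP_{AF}\,d\nu_Y=\frac1mI$.
\end{lem}

\begin{proof}
Consider the continuous function $J(A)=\int_Y\log(\|AF\|/\|F\|)\,d\nu_Y$ on $\SL_m(\C)$. Suppose $\|A_j\|\to\infty$, and pass to a subsequence with $A_j/\|A_j\|\to A_\infty\neq0$. As $A_\infty F\neq0$ almost everywhere,
\[
\frac{\log(\|A_jF\|/\|F\|)}{\log\|A_j\|}\to1\quad\text{a.e.}
\]
This ratio lies in $[1-m,1]$, because $\|A_j^{-1}\|\leq\|A_j\|^{m-1}$. Hence $J(A_j)\to\infty$, and so $J$ attains its minimum at some $A$. Differentiating $J(e^{sH}A)$ at $s=0$ gives $\int\tr(HP_{AF})\,d\nu_Y=0$ for every traceless Hermitian $H$. Thus $\int P_{AF}\,d\nu_Y$ is scalar, and its trace is $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hersch}]
Replace $F$ by the form $AF$ of Lemma \ref{lem:balance}, and write $P=P_F$ and $\psi=\log\|F\|$. Fix $t>0$ and put
\[
\beta=k\log\cosh t,\qquad\alpha_\theta=r_\theta a_tr_{-\theta},\qquad
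M\phi(x)=\int_0^{2\pi}\phi(\alpha_\theta x)\,\frac{d\theta}{2\pi}.
\]

Let $x\in X$ have differential $\omega$. For $|\zeta|<1$, the real linear map $z\mapsto(\cosh t)(z+\zeta\bar z)$ lies in $\GL_2^+(\R)$. Applying it to $x$ gives a disc
\[
\zeta\mapsto x_\zeta=(\cosh t)(\omega+\zeta\bar\omega)\in\hat X .
\]
This disc is holomorphic, since its period coordinates are affine in $\zeta$. Its center is $(\cosh t)\,x$, and at $\zeta=e^{2i\theta}\tanh t$ it passes through $\alpha_\theta x$. Lift the disc to $\U$. The functions $\log\|F(x_\zeta)\|$ and $\log|\langle F(x_\zeta),F(x)\rangle|$ are subharmonic, and they do not depend on the choice of lifts. When $F(x)\neq0$, the sub-mean value inequality and Condition 1 give
\begin{align}
M\psi(x)&\geq\psi(x)-\beta,\label{eq:sub1}\\
\int_0^{2\pi}\log|\langle F(\alpha_\theta x),F(x)\rangle|\,\frac{d\theta}{2\pi}&\geq2\psi(x)-\beta.\label{eq:sub2}
\end{align}

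We claim that
\begin{equation}\label{eq:drift}
\int_Y(M\psi-\psi)\,d\nu_Y\leq0 .
\end{equation}
By Condition 3, the truncation $\psi_N=\max(\psi,-N)$ is integrable, so $M\psi_N-\psi_N$ has integral zero. It is at least $-\beta$ by \eqref{eq:sub1}, and it tends to $M\psi-\psi$ almost everywhere as $N\to\infty$. Fatou's lemma gives \eqref{eq:drift}.

Now $\tr(P(x)P(y))=|\langle F(y),F(x)\rangle|^2/(\|F(x)\|^2\|F(y)\|^2)$. So \eqref{eq:sub2} reads
\[
\int_0^{2\pi}\log\tr\bigl(P(x)P(\alpha_\theta x)\bigr)\,\frac{d\theta}{2\pi}\geq-2\beta-2\bigl(M\psi(x)-\psi(x)\bigr).
\]
Integrate over $Y$, and use \eqref{eq:drift} and Jensen's inequality. Since $P$ and $\nu_Y$ are $K$-invariant, the average over $\theta$ can then be dropped, and we obtain
\begin{equation}\label{eq:slow}
\int_Y\tr\bigl(P(x)P(a_tx)\bigr)\,d\nu_Y\geq(\cosh t)^{-2k}.
\end{equation}

The entries of $P-\frac1mI$ are bounded $K$-invariant functions of mean zero. Let $\mathfrak m$ be the sum of their spectral measures. Its mass is $\tr\bigl((P-\frac1mI)^2\bigr)=1-\frac1m$, and by ergodicity it is supported in $[\lambda_1(Y),\infty)$. By \eqref{eq:spec}, the left side of \eqref{eq:slow} equals $\frac1m+\int\varphi_\lambda(t)\,d\mathfrak m$. Therefore
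\[
\int\frac{1-\varphi_\lambda(t)}{t^2}\,d\mathfrak m(\lambda)\leq\frac{1-(\cosh t)^{-2k}}{t^2}.
\]
Let $t\to0$. By \eqref{eq:sph} and Fatou's lemma, $(1-\frac1m)\lambda_1(Y)\leq\int\lambda\,d\mathfrak m\leq k$.
\end{proof}

As a check on normalizations, take genus one and level two. The centered roots of the Weierstrass cubic give $k=m=2$. The resulting bound $4$ is Hersch's bound $8\pi/\mathrm{area}$ for the thrice punctured sphere.

\section{Forms of small weight}\label{sec:construct}

\subsection{Normal forms}

Each component in Theorem \ref{thm:false} comes from a simple plane curve singularity $f_0$. In the table, $h$ is the Coxeter number, and $f_0$ is homogeneous of degree $h$ when $x$ and $y$ have weights $w_x$ and $w_y$.
\begin{center}
\begin{tabular}{llllll}
\toprule
type & $\M$ & $f_0$ & $h$ & $(w_x,w_y)$ & monomials $\phi_1,\ldots,\phi_r$\\
\midrule
$A_{2g}$ & $\HH^{\hyp}(2g-2)$ & $y^2-x^{h}$ & $2g+1$ & $(1,h/2)$ & $x^i,\ i\leq h-2$\\
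$A_{2g+1}$ & $\HH^{\hyp}(g-1,g-1)$ & $y^2-x^{h}$ & $2g+2$ & $(1,h/2)$ & $x^i,\ i\leq h-2$\\
$E_6$ & $\HH^{\mathrm{odd}}(4)$ & $y^3+x^4$ & $12$ & $(3,4)$ & $x^iy^j,\ i\leq2,\ j\leq1$\\
$E_7$ & $\HH(3,1)$ & $y^3+x^3y$ & $18$ & $(4,6)$ & $1,x,\ldots,x^4,y,xy$\\
$E_8$ & $\HH^{\mathrm{even}}(6)$ & $y^3+x^5$ & $30$ & $(6,10)$ & $x^iy^j,\ i\leq3,\ j\leq1$\\
\bottomrule
\end{tabular}
\end{center}
In every row $w_x+w_y=1+h/2$, and the rank is $r=2g+|\Sigma|-1$.

For $b\in B=\C^r$ let $f_b=f_0+\sum_jb_j\phi_j$. This is the miniversal deformation of $f_0$. Give $b_j$ the degree $d_j=h-\deg\phi_j>0$, put $|b|=\max_j|b_j|^{1/d_j}$, and let $s\in\C$ act by $(s\cdot b)_j=e^{d_js}b_j$.

Let $B^\circ$ be the set of $b$ for which the affine curve $f_b=0$ is smooth. For such $b$, let $C_b$ be its smooth completion and let $\omega_b=dx/\partial_yf_b$. The zeros of $\omega_b$ are the points at infinity. Near these points, the family of curves and the form $\omega_b$ extend holomorphically, without degeneration, over all of $B$. In type $A_{2g+1}$ we label the two zeros by the sign of $y/x^{g+1}$. The substitution $\sigma_s(x,y)=(e^{w_xs}x,e^{w_ys}y)$ gives an isomorphism
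\begin{equation}\label{eq:scale}
\sigma_s:\bigl(C_b,\,e^{-(h-2)s/2}\omega_b\bigr)\to\bigl(C_{s\cdot b},\,\omega_{s\cdot b}\bigr).
\end{equation}

Write $\hat\M=\Gamma\backslash\hat X$ for the component without the area constraint. The following description is classical for hyperelliptic curves. For the exceptional types see Pinkham \cite{Pinkham}, Looijenga and Mondello \cite{LM}, and Giannini \cite{Giannini}.

\begin{prop}\label{prop:normal}
The map $b\mapsto(C_b,\omega_b)$ identifies the orbifold $\hat\M$ with the quotient of $B^\circ$ by the finite cyclic group of substitutions $\sigma_s$, $s\in\frac{4\pi i}{h-2}\Z$.
\end{prop}

The reason is that Riemann--Roch recovers $x$ and $y$ from the divisor of $\omega$, up to scalar factors and the addition of lower monomials. The choice of the $\phi_j$ removes the additive ambiguity.

Let $\Pi=\pi_1(B^\circ)$, and let $\Pi(q)$ be the kernel of its action on $H_1(C_b,\Z/q\Z)$. Let $\xi\in\pi_1^{\mathrm{orb}}(\hat\M)$ be the central element given by the loop $e^{i\theta}\omega$, $0\leq\theta\leq2\pi$. By \eqref{eq:scale} and Proposition \ref{prop:normal}, $\pi_1^{\mathrm{orb}}(\hat\M)=\Pi\cdot\langle\xi\rangle$. The curve is constant along $\xi$, so $\xi$ acts trivially on homology. Hence for a component $Y$ of $\M(q)$,
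\begin{equation}\label{eq:pi1}
\pi_1^{\mathrm{orb}}(\hat Y)=\Pi(q)\cdot\langle\xi\rangle ,
\end{equation}
and $\U$ is the universal cover of $B^\circ$.

We need three standard facts about simple singularities \cite{Brieskorn,Slodowy,AGV}. Let $W$ be the Weyl group of the given type, acting on $\mathfrak h\cong\C^r$.
\begin{description}
\item[(S1)] There is a graded isomorphism $B\cong\mathfrak h/W$, with linear forms on $\mathfrak h$ in degree $1$, under which $B^\circ$ is the set of regular orbits.
\item[(S2)] $\Pi$ is the Artin group of $W$. Its standard generators map to the simple reflections. They act on $C_b$ by Dehn twists in curves that form a basis of $H_1(C_b\setminus\Sigma,\Z)$ and intersect according to the Dynkin diagram.
\item[(S3)] If $b\neq0$, the singular points of $f_b=0$ correspond to the components of a proper subdiagram. In particular their Milnor numbers have sum less than $r$.
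\end{description}

\subsection{Growth in the cusp}

Let $\sys$ denote the length of the shortest saddle connection.

\begin{lem}\label{lem:sys}
There is $C>0$ such that $\sys(C_b,\omega_b)\leq C|b|^{-(h-2)/2}$ for all $b\in B^\circ$.
\end{lem}

\begin{proof}
By \eqref{eq:scale} both sides scale in the same way, and $\{|b|=1\}$ is compact. So it is enough to bound $\sys$ for $b\in B^\circ$ near a given non-zero point $b_*\in B$.

Choose disjoint open Milnor balls around the singular points of $f_{b_*}=0$, and let $N_b$ be the part of $C_b$ inside them. For $b\in B^\circ$ near $b_*$ this is a union of Milnor fibres, so $H_1(N_b)$ has rank less than $r$ by (S3).

The compact bordered surfaces $C_b\setminus N_b$ and the forms $\omega_b$ on them vary smoothly in a full neighborhood of $b_*$. Every component of $C_b\setminus N_b$ contains a point of $\Sigma$, because every irreducible component of the affine curve $f_{b_*}=0$ is unbounded. Hence there is $R>0$ such that, for $b$ near $b_*$, all of $C_b\setminus N_b$ lies within flat distance $R$ of $\Sigma$.

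Suppose $\sys(C_b,\omega_b)>2R$. Then the closed $R$-neighborhood of $\Sigma$ is a disjoint union of embedded discs, one around each zero. Its complement lies in $N_b$ and carries all the homology of $C_b\setminus\Sigma$. So $H_1(N_b)$ surjects onto $H_1(C_b\setminus\Sigma)$, which has rank $r$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $m\geq 2$ and $d>0$. Let $F:\U\to\C^m$ be holomorphic with linearly independent coordinates, and suppose that
\[
F(s\cdot b)=e^{ds}F(b),\qquad\|F(b)\|\ll|b|^d .
\]
If every element of $\Pi(q)$ multiplies $F$ by a constant of modulus one, then
\[
\lambda_1(\M(q))\leq\frac{2d}{h-2}\cdot\frac m{m-1}.
\]
\end{prop}

\begin{proof}
We check Definition \ref{def:form} on a component $Y$ of $\M(q)$. By \eqref{eq:scale}, Condition 1 holds with $k=2d/(h-2)$. In particular $\xi$ multiplies $F$ by $e^{-2\pi ik}$, so Condition 2 follows from \eqref{eq:pi1}. By Lemma \ref{lem:sys},
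\[
\log^+\|F\|\ll1+\log^+(1/\sys).
\]
The right side is integrable, since $\nu(\sys<\tau)=O(\tau^2)$ by Masur and Smillie \cite{MasurSmillie}. Now apply Proposition \ref{prop:hersch}.
\end{proof}

It remains to choose $F$. In each case below, its coordinates are homogeneous and integral over $\C[B]$, so the bound $\|F\|\ll|b|^d$ holds. In type $A$ we put $n=h$ and write the curve as
\[
y^2=x^n+c_2x^{n-2}+\cdots+c_n=\prod_{i=1}^n(x-z_i).
\]
Here $c_j$ has degree $j$, and $\Pi$ is the braid group $B_n$.

\subsection{The case $q=1$}

In type $A$ take $F=(c_2^2,c_4)$. It is single valued on $B^\circ$, with $d=4$ and $m=2$. Proposition \ref{prop:criterion} gives
\[
\lambda_1(\M)\leq\frac{16}{n-2}.
\]
With $n=2g+1$ and $n=2g+2$, this is Part \textbf{A} of Theorem \ref{thm:false}.

\subsection{The case $q=2$}

Let $F:\U\to\mathfrak h$ be a lift of $\U\to B^\circ\subset\mathfrak h/W$. By (S1) it has $d=1$ and $m=r$, and $\Pi$ acts on it through $W$.

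Let $Q$ be the root lattice. Modulo $2$, the Picard--Lefschetz formula for a Dehn twist agrees with the formula for a reflection. So by (S2), $\Pi$ acts on $H_1(C_b,\F_2)$ as $W$ acts on the quotient of $Q/2Q$ by the radical of its bilinear form. The kernel of this action of $W$ lies in $\{\pm1\}$. In type $A$ it is trivial, being a normal subgroup of $S_n$, $n\geq5$, that contains no $3$-cycle. It is trivial for $E_6$ and equals $\{\pm1\}$ for $E_7$ and $E_8$ \cite[Chapter VI, \S4, Exercises 1--3]{Bourbaki}.

Thus $\Pi(2)$ multiplies $F$ by signs, and
\[
\lambda_1(\M(2))\leq\frac{2r}{(h-2)(r-1)}.
\]
For $(r,h)=(6,12)$, $(7,18)$, $(8,30)$ and $(2g+1,2g+2)$, this is Part \textbf{C} of Theorem \ref{thm:false}.

\subsection{The case $q=3$}

Let $\M=\HH(2)$, so $n=5$. The Shephard--Todd group $G_{32}\subset\mathrm U(4)$ is irreducible, has order $155520$, and has basic invariants of degrees $12,18,24,30$. It is generated by reflections, all of order $3$. Orlik and Solomon \cite{OS} showed that it has the same discriminant as the Weyl group of type $A_4$. That is, basic invariants $c_2,\ldots,c_5$ can be chosen, with $c_j$ of polynomial degree $6j$, so that the isomorphism $\C^4/G_{32}\cong B$ takes the regular orbits to $B^\circ$. Explicit formulas, and the classical relation with $3$-torsion, are given by Calegari, Chidambaram and Roberts \cite{CCR}.

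Let $F:\U\to\C^4$ be a lift of $\U\to B^\circ$. It has $d=\frac16$ and $m=4$. The group $B_5$ acts on $F$ through a surjection $B_5\to G_{32}$ which sends the standard generators to reflections. By Coxeter \cite{Coxeter}, the quotient of $B_5$ by the cubes of its generators has order $155520$, so this quotient is $G_{32}$.

The monodromy $B_5\to\Sp_4(\F_3)$ is surjective \cite{ACampo} and kills these cubes. As $|\Sp_4(\F_3)|=51840$, the image of $\Pi(3)$ in $G_{32}$ is a normal subgroup of order $3$. An element of order $3$ cannot invert this subgroup, so it is central. By Schur's lemma it consists of scalars. Proposition \ref{prop:criterion} now gives
\[
\lambda_1(\M(3))\leq\frac19\cdot\frac43=\frac4{27}.
\]

\subsection{The case $q=4$}

Let $\M=\HH^{\hyp}(2g-2)$, so $n=2g+1$. Take
\[
F=\bigl(\sqrt{z_i-z_j}\,\bigr)_{i<j},\qquad d=\tfrac12,\qquad m=\tbinom n2=g(2g+1).
\]
The standard generator $A_{ij}$ of the pure braid group changes the sign of $\sqrt{z_i-z_j}$ and fixes the other coordinates. So the coordinates transform by distinct characters, and they are linearly independent.

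We claim that $\Pi(4)$ fixes $F$. This follows from the description of the level four braid group by Brendle and Margalit \cite{BM}, and we include the short argument. By the case $q=2$, an element of $\Pi(4)$ is a pure braid. Let $n_{ij}$ be its exponent sum in $A_{ij}$. The braid $A_{ij}$ acts on $C_b$ as the square of the Dehn twist in a curve $\gamma_{ij}$ lying over an arc from $z_i$ to $z_j$. So our element acts on $H_1(C_b,\Z/4\Z)$ by
\[
v\mapsto v+2\sum_{i<j}n_{ij}\,(v\cap\gamma_{ij})\,\gamma_{ij}.
\]
This map is the identity, so $\sum n_{ij}\,\gamma_{ij}\otimes\gamma_{ij}=0$ modulo $2$. As $n$ is odd, $H_1(C_b,\F_2)$ is the space of vectors of sum zero in $\F_2^n$, with $\gamma_{ij}=e_i+e_j$. The coefficient of $e_i\otimes e_j$ in the sum is $n_{ij}$. Hence all the $n_{ij}$ are even, which proves the claim.

Since $m-1=(2g-1)(g+1)$, Proposition \ref{prop:criterion} gives
\[
\lambda_1(\M(4))\leq\frac1{2g-1}\cdot\frac m{m-1}=\frac{g(2g+1)}{(g+1)(2g-1)^2}.
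\]
This decreases with $g$ and equals $\frac{21}{100}$ at $g=3$. Together with the case $q=3$, it proves Part \textbf{B} and completes the proof of Theorem \ref{thm:false}. \qed

\end{document}
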